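\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.04in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\paperparagraph}[1]{\paragraph{\normalfont\itshape #1}}
\title{Random Codes As Asymptotic Minimizers Of Ball Discrepancy\\
In Spherical, Euclidean, And Hamming Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The balls around a perfect code cover every point once, while the number of
balls around a random code that cover a point is approximately Poisson. We
prove that in high dimension no arrangement of equal spherical caps or equal
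Euclidean balls is more uniform than a random one. At density \(\mu\), every
convex function of the covering number has asymptotically at least its Poisson
mean. In particular, at most a fraction \(1-e^{-\mu}+o(1)\) of the space can be
covered, which settles a problem going back to Erd\H{o}s, Few, and Rogers. It
follows that the largest equal-power code with a given error probability on
the Gaussian channel has size \(e^{-\gamma}+o(1)\) times Shannon's
sphere-packing bound, where \(\gamma\) is Euler's constant, and that Zador's
upper bound for quantizers has relative error \(o(1/n)\). In \(q\)-ary Hamming
space, for radii proportional to the length, we show that random codes
asymptotically minimize the quadratic discrepancy and all higher moments of the
covering number, and that every asymptotic minimizer of the quadratic
discrepancy has Poisson statistics.
\end{abstract}

\section{Introduction}

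Place equal balls around the words of a code and count the balls containing a
given point. For a perfect code this count is always one. For a random code of
the same size it is approximately Poisson, and a fraction \(1/e\) of the space
is left uncovered. Perfect codes exist for very few parameters. Where between
these two behaviors does the best code lie when the dimension is large?

Quadratic ball discrepancy, the variance of the count summed over the radii,
is one way to make the question precise. It was studied on the sphere by
Stolarsky \cite{Stolarsky} and in binary Hamming space by Barg \cite{Barg}, who
proved that binary perfect codes minimize it. Zabokritskiy \cite{Zab} showed
that over every alphabet the minimizers are exactly the perfect codes, provided
that one exists, and asked what happens when none does. A stability version
appears in \cite{GZ}. We address this question one radius at a time, at the
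radii where the total volume of the balls is comparable to that of the space.

Let \(\C\) be a code with \(N\) points in a sphere, a flat torus, or a Hamming
space. Fix a radius, let \(\Omega\) be the normalized volume of a ball, and put
\[
 Z(x)\triangleq|\{c\in\C:\ x\text{ lies in the ball around }c\}|.
\]
We regard \(Z\) as a random variable by choosing \(x\) uniformly; the code is
arbitrary and fixed. The mean \(\E Z=N\Omega\) is the \emph{density} of the
arrangement. Let \(Y_\mu\) denote a Poisson variable with mean \(\mu\). A
sequence of arrangements whose densities tend to \(\mu\) \emph{obeys the Poisson
bound} if
\begin{equation}\label{eq:poisson}
 \liminf\E f(Z)\geq\E f(Y_\mu)
 \qquad\text{for every convex }f:\mathbb Z_{\geq0}\to\mathbb R.
\end{equation}
The choice \(f(z)=|z-\mu|^p\) gives the \(L_p\) discrepancy at the chosen
radius, and \(f(z)=\one_{\{z=0\}}\) gives the uncovered fraction. Our main
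result is that on spheres and in Euclidean space every sequence of arrangements
obeys \eqref{eq:poisson} as the dimension and the number of balls grow.

\paperparagraph{Random coding bounds and the present problem}
Erd\H{o}s, Few, and Rogers \cite{EFR} studied how much of \(\mathbb R^n\) can
be covered by equal balls of a given density. At density one they showed that a
fixed positive fraction remains uncovered for large \(n\), but their bound is
far from the random value \(1/e\). Hoehner and Kur \cite{HK} obtained the sharp
value on the sphere for antipodal arrangements of at most \(e^{o(\sqrt n)}\)
caps. Our theorem assumes no symmetry and allows any number of caps, so it
applies to codes of positive rate.

The same gap appears in information theory. Shannon \cite{Shannon} bounded the
best code for the Gaussian channel on one side by a random code and on the
other by a hypothetical perfect code. The logarithm of the optimal code size is
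known up to \(O(1)\) \cite{PPV,TT}, and Moulin \cite{Moulin} bounded the
corresponding constant for memoryless channels to within a few nats. Zador's
two bounds for quantizers \cite{Zador,CS} compare the same two objects. To our
knowledge, the constant was not known for either the Gaussian channel or the
quantizer problem. We show that in both it is given by the random code.

The proofs adapt several known ideas. Lemma~\ref{lem:obtuse} is analogous to
Talagrand's positivity principle for spin glasses \cite{Talagrand}. The
interpolation in Section~\ref{sec:interpolation} is in the spirit of Slepian's
inequality \cite{Slepian} and of the monotone couplings used in Poisson
approximation \cite{BHJ}. In Hamming space we treat the distances to nearby
codewords as a stationary particle system. That such systems are mixed Poisson
when the particles move independently goes back to Liggett \cite{Liggett}; see
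also \cite{RA,AA}. Here the independence has to be derived.

\paperparagraph{Parameter range}
On the sphere the cap radius may depend on the dimension in any way, as long as
\(N\to\infty\). In Hamming space we take the radius proportional to the length.
Some growth of the radius is necessary there, as the Hamming codes show. Our
Hamming results are less complete than the continuous ones: the moment bounds
hold for all codes, but we prove the full bound \eqref{eq:poisson} only under
an additional hypothesis. We say nothing about the existence of perfect codes
correcting one or two errors over non-prime-power alphabets; see
\cite{Bennett} for that problem.

\paperparagraph{Contributions}
\begin{itemize}
\item All high-dimensional arrangements of equal caps or equal Euclidean balls
obey the Poisson bound.
\item The optimal equal-power code size for the Gaussian channel is determined
up to a factor \(1+o(1)\), and the optimal quantizer constant up to a factor
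\(1+o(1/n)\).
\item In Hamming space, the minimum quadratic discrepancy at a linear radius
and fixed density is determined asymptotically, together with the limiting law
of \(Z\) for all minimizers.
\end{itemize}

\paperparagraph{Organization}
Section~\ref{sec:results} states the results. Section~\ref{sec:overlap} shows
that a typical point does not see two nearby codewords at an obtuse angle, and
Section~\ref{sec:interpolation} deduces the Poisson bound.
Section~\ref{sec:hamming} treats Hamming spaces.
Section~\ref{sec:applications} gives the applications to channel coding and
quantization.

\section{Main results and notation}\label{sec:results}

Throughout, \(n\to\infty\), the code and the radius depend on \(n\), and the
density tends to some \(\mu\in(0,\infty)\). Logarithms are natural. The phrase
\emph{with high probability} refers to the uniform point \(x\). A periodic
arrangement in \(\mathbb R^n\) is regarded as a finite code in a torus.

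\begin{theorem}[No arrangement is more uniform than a random one]
\label{thm:main}
The Poisson bound \eqref{eq:poisson} holds for
\begin{enumerate}
\item[(a)] every sequence of arrangements of \(N\to\infty\) equal caps on
\(\mathbb S^{n-1}\);
\item[(b)] every sequence of periodic arrangements of equal balls in
\(\mathbb R^n\).
\end{enumerate}
In particular, the covered fraction is at most \(1-e^{-\mu}+o(1)\), and
\(\Var Z\geq\mu-o(1)\). If \(\Var Z\to\mu\), then \(Z\) converges in
distribution to \(Y_\mu\).
\end{theorem}

The bounds are sharp, because for \(N\) independent uniform centers \(Z\) is
binomial with parameters \(N\) and \(\Omega\). Periodicity is only a
convenience: an arrangement that has a density can be approximated by repeating
its restriction to a large cube.

\subsection{Hamming spaces}

Let \(G\) be an alphabet of size \(q\), and let \(V_t\) be the number of points
in a ball of radius \(t\) in \(G^n\). The contribution of this radius to the
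total discrepancy of \cite{Barg,Zab} is
\[
 D_t(\C)\triangleq\sum_{x\in G^n}\Bigl(\frac{Z(x)}N-\frac{V_t}{q^n}\Bigr)^2
 =\frac{q^n}{N^2}\Var Z.
\]
Write \(A_w\triangleq N^{-1}|\{(a,b)\in\C^2:d(a,b)=w\}|\). We call the distance
distribution \emph{nearly binomial} if, uniformly in \(w\geq1\),
\begin{equation}\label{eq:binomial}
 A_w\leq e^{o(n)}\,\frac N{q^n}\binom nw(q-1)^w .
\end{equation}

\begin{theorem}[Discrepancy minimizers in Hamming space]\label{thm:hamming}
Fix \(q\geq2\) and \(0<\delta<1-1/q\). Let \(\C\subseteq G^n\) be any sequence
of codes, with \(t/n\to\delta\) and \(NV_t/q^n\to\mu\).
\begin{enumerate}
\item[(a)] The balls do not form an approximate tiling:
\(\limsup\Pr(Z=1)<1\).
\item[(b)] For every \(k\geq2\),
\(\ \liminf\E[Z(Z-1)\cdots(Z-k+1)]\geq\mu^k\). Consequently,
\[
 \min_{|\C|=N}D_t(\C)=(1+o(1))\,\frac{V_t}N .
\]
\item[(c)] If \(D_t(\C)=(1+o(1))V_t/N\), then \(Z\) converges in distribution
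to \(Y_\mu\).
\item[(d)] If the distance distribution is nearly binomial, then the Poisson
bound \eqref{eq:poisson} holds.
\end{enumerate}
\end{theorem}

Neither linearity nor any arithmetic condition on \(q\) is assumed. The
function \(Z/\E Z\) is the density of a uniform codeword perturbed by uniform
noise on a ball. In the language of smoothing \cite{PB,Zab}, part (b) therefore
says that random codes asymptotically minimize the R\'enyi divergence from the
uniform distribution for every integer order \(k\geq2\).

\subsection{Channel coding and quantization}

Fix a signal-to-noise ratio \(S>0\) and \(0<\varepsilon<1\). Let
\(M^*(n,\varepsilon)\) be the largest number of vectors of norm \(\sqrt{nS}\)
in \(\mathbb R^n\) that can be decoded from standard Gaussian noise with
average error probability at most \(\varepsilon\). Let \(\Theta\) be the angle
between the sent and received vectors, and let \(\Omega(\varphi)\) be the
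measure of a cap of angular radius \(\varphi\). Shannon's sphere-packing bound
\cite{Shannon} is
\[
 M^*(n,\varepsilon)\leq M_{\rm sp}(n,\varepsilon)\triangleq
 1/\Omega(\varphi_\varepsilon),
 \qquad\text{where }\Pr(\Theta>\varphi_\varepsilon)=\varepsilon .
\]

\begin{corollary}[The Gaussian channel]\label{cor:channel}
With \(\gamma\) denoting Euler's constant,
\[
 \lim_{n\to\infty}\frac{M^*(n,\varepsilon)}{M_{\rm sp}(n,\varepsilon)}
 =e^{-\gamma}=0.5614\ldots
\]
\end{corollary}

Let \(v_n\) be the volume of the unit ball in \(\mathbb R^n\), and let \(G_n\)
be the infimum of \(n^{-1}\E\,d(x,\C)^2\) over periodic sets with one point per
unit volume. Zador's bounds \cite{Zador}, \cite[Ch.~2]{CS} state that
\begin{equation}\label{eq:zador}
 \frac n{n+2}\leq n\,v_n^{2/n}G_n\leq\Gamma\Bigl(1+\frac2n\Bigr).
\end{equation}
The two sides are \(1-2/n+O(n^{-2})\) and \(1-2\gamma/n+O(n^{-2})\).

\begin{corollary}[Optimal quantizers]\label{cor:quantizer}
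We have \(n\,v_n^{2/n}G_n=1-2\gamma/n+o(1/n)\).
\end{corollary}

\subsection{Test functions}

For integers \(k\geq1\), put \(f_k(z)\triangleq(k-z)_+\).

\begin{lemma}\label{lem:test}
If \eqref{eq:poisson} holds for every \(f_k\), then it holds for every convex
\(f\). If moreover \(\Var Z\to\mu\), then \(Z\) converges in distribution to
\(Y_\mu\).
\end{lemma}

\begin{proof}
Let \(f^{(K)}\) agree with \(f\) on \(\{0,\ldots,K+1\}\) and be affine from
\(K\) on. It is the sum of an affine function and a nonnegative combination of
\(f_1,\ldots,f_K\), so it satisfies \eqref{eq:poisson} because \(\E Z\to\mu\).
Since \(f^{(K)}\) increases to \(f\), monotone convergence gives the first
claim.

For the second, note that \(\sum_{k\geq1}(z-k)_+=\binom z2\). Each
\(\E(Z-k)_+\) is asymptotically at least its Poisson value, and their sum
converges to the sum of the Poisson values. Hence each term converges. Taking
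second differences in \(k\) gives \(\Pr(Z=k)\to\Pr(Y_\mu=k)\) for \(k\geq1\),
and \(Z\) is tight.
\end{proof}

We also use Le Cam's inequality \cite{LeCam}: a sum of independent Bernoulli
variables with means \(p_i\) is within total variation distance \(\sum p_i^2\)
of the Poisson variable with the same mean. The function
\(\lambda\mapsto\E f_k(Y_\lambda)\) has derivative
\(-\Pr(Y_\lambda\leq k-1)\), so it is decreasing and convex. Suppose that,
given \(x\), a variable \(W\) is a sum of independent Bernoulli variables whose
means are at most \(\epsilon\) and add up to \(\Lambda(x)\). Since
\(0\leq f_k\leq k\), the inequalities of Le Cam and Jensen give
\begin{equation}\label{eq:lecam}
 \E f_k(W)\geq\E f_k(Y_{\E\Lambda})-k\epsilon\,\E\Lambda .
\end{equation}

\section{Depths and overlaps}\label{sec:overlap}

This section and the next treat both parts of Theorem~\ref{thm:main} together.

\subsection{Local geometry}

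We rescale distances so that one unit multiplies the volume of a ball by about
\(e\). On the sphere, let the caps be \(\{x:\ip xc\geq\rho\}\), and put
\(\sigma\triangleq\sqrt{1-\rho^2}\). Since \(\Omega\to0\) and
\(\sqrt n\ip xc\) is asymptotically standard normal, we have
\(\rho\sqrt n\to\infty\). Define the \emph{depth} of a codeword, the
\emph{overlap} of two codewords, and the unit of length by
\[
 r_c(x)\triangleq\frac{n\rho}{\sigma^2}\bigl(\rho-\ip xc\bigr),\qquad
 Q(a,b)\triangleq\frac{\ip ab-\rho^2}{\sigma^2},\qquad
 h\triangleq\frac\sigma{n\rho}.
\]
In Euclidean space, scale the balls to radius one and pass to a sublattice of
periods so that balls of radius ten embed in the torus. Put
\[
 r_c(x)\triangleq\frac n2\bigl(d(x,c)^2-1\bigr),\qquad
 Q(a,b)\triangleq1-\frac{d(a,b)^2}2,\qquad h\triangleq\frac1n .
\]
In both cases depth increases with distance, and the ball around \(c\) is
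\(\{r_c\leq0\}\). Let \(u_c(x)\) be the unit tangent vector at \(x\) pointing to
\(c\). A \emph{step of size \(\tau\)} in a unit tangent direction \(w\) moves a
distance \(\tau h\) along the geodesic in that direction.

\begin{lemma}\label{lem:geometry}
The following estimates hold uniformly for bounded values of \(r\),
\(r_a(x)\), and \(r_b(x)\).
\begin{enumerate}
\item[(i)] The set \(\{r_a\leq r\}\) has measure \((e^r+o(1))\Omega\).
\item[(ii)] \(\ip{u_a(x)}{u_b(x)}=Q(a,b)+o(1)\).
\item[(iii)] If \(y\) is obtained from \(x\) by a step of size
\(\tau=O(\sqrt n)\) in direction \(w\), then
\[
 r_a(y)-r_a(x)=(1+o(1))\frac{\tau^2}{2n}-(1+o(1))\,\tau\ip w{u_a(x)},
\]
where the two factors \(1+o(1)\) do not depend on \(w\).
\end{enumerate}
\end{lemma}

\begin{proof}
In Euclidean space the measure in (i) is \((1+2r/n)^{n/2}\Omega\). Parts (ii)
and (iii) are the law of cosines, with \(d(x,a)\) and \(d(x,b)\) equal to
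\(1+O(1/n)\).

On the sphere, if \(r_a(x)=r\), then
\[
 \ip xa=\rho-\frac{r\sigma^2}{n\rho},\qquad
 1-\ip xa^2=\sigma^2\Bigl(1+\frac{2r}n-\frac{r^2\sigma^2}{n^2\rho^2}\Bigr).
\]
The density of \(r_a\) is proportional to the last bracket raised to the power
\((n-3)/2\). This power tends to \(e^r\) because \(n\rho^2\to\infty\), and it is
at most \(e^{r(n-3)/n}\). Dominated convergence gives (i).

Write \(a=\ip xa\,x+(1+o(1))\sigma u_a(x)\), and similarly for \(b\). Part (ii)
follows from \(\ip xa\ip xb=\rho^2+o(\sigma^2)\). For (iii), substitute
\(y=x\cos\tau h+w\sin\tau h\) and use \(\tau h\to0\) and
\(\ip xa=(1+o(1))\rho\).
\end{proof}

By (i), the expected number of codewords of depth at most \(r\) tends to
\(\mu e^r\). This is the only information about the code that we shall use.

\subsection{Absence of obtuse pairs}

A random step increases the depth of every nearby codeword. Run backwards, the
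same step brings these codewords close again. For a pair with negative overlap,
such a return is too unlikely to be made up for by the number of available
pairs.

\begin{lemma}\label{lem:obtuse}
Fix \(D>0\) and \(0<\eta<1\). With high probability, there are no \(a,b\in\C\)
with \(|r_a(x)|,|r_b(x)|\leq D\) and \(Q(a,b)\leq-\eta\).
\end{lemma}

\begin{proof}
Let \(\mathcal E\) be the event that such a pair exists. On \(\mathcal E\), let
\((a,b)\) be the first such pair in a fixed ordering. Fix a large \(m\), and
obtain \(y\) from \(x\) by a step of size \(\sqrt{mn}\) in a uniformly random
direction. Then \((x,y)\) and \((y,x)\) have the same law.

Let \(\mathcal E'\subseteq\mathcal E\) be the event that, in addition,
\begin{itemize}
\item \(r_a(y)\) and \(r_b(y)\) lie in
\(I\triangleq[m/2-m^{2/3},\,m/2+m^{2/3}]\);
\item at most \(\exp(m/2+2m^{2/3})\) codewords \(c\) have \(r_c(y)\in I\).
\end{itemize}
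Given \(x\), Lemma~\ref{lem:geometry}(iii) shows that each of the two depths
changes by an asymptotically normal amount with mean \(m/2\) and variance
\(m\). Since \(y\) is uniform, Markov's inequality shows that the second
condition fails with probability at most \(\mu\exp(-m^{2/3})+o(1)\). Thus
\(\limsup_n\Pr(\mathcal E\setminus\mathcal E')\) tends to zero as
\(m\to\infty\).

Now condition on \(y\), so that \(x\) is obtained from \(y\) by a step of the
same size in a uniform direction \(w\). Consider any fixed pair \(a',b'\) with
depths at \(y\) in \(I\) and overlap at most \(-\eta\). By
Lemma~\ref{lem:geometry},
\[
 r_{a'}(x)+r_{b'}(x)\geq2m-2m^{2/3}-o(1)-\sqrt{mn}\,\ip wu,
\]
where \(u=(1+o(1))u_{a'}(y)+(1+o(1))u_{b'}(y)\) does not depend on \(w\) and
satisfies \(|u|^2\leq2(1-\eta)+o(1)\). For large \(m\), the left side can be at
most \(2D\) only if \(\sqrt n\ip wu\geq2\sqrt m-3m^{1/6}\). By the normal
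approximation, this has probability at most
\[
 \exp\Bigl(-\frac{m-3m^{2/3}}{1-\eta}\Bigr)+o(1).
\]
On \(\mathcal E'\) there are at most \(\exp(m+4m^{2/3})\) such pairs. The union
bound gives
\[
 \limsup_n\Pr(\mathcal E')\leq
 \exp\Bigl(-\frac{\eta m}{1-\eta}+O(m^{2/3})\Bigr).
\]
Letting \(m\to\infty\) proves the lemma.
\end{proof}

\section{The Poisson bound for caps and Euclidean balls}
\label{sec:interpolation}

By Lemma~\ref{lem:obtuse}, moving away from one nearby codeword brings no other
codeword appreciably closer. This allows us to replace the balls by larger
balls, each counted with small probability, without making the arrangement less
uniform. The resulting count is nearly a mixture of Poisson variables.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:test}, it suffices to treat \(f=f_k\). Fix \(j>0\), and put
\(B_c\triangleq\{r_c\leq0\}\) and \(B'_c\triangleq\{r_c\leq j\}\). Let
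\(\epsilon\) be the ratio of the measure of \(B_c\) to that of \(B_c'\), so
that \(\epsilon\to e^{-j}\).

\paperparagraph{The interpolation}
For \(s\in[0,1]\), let \((X_c)_{c\in\C}\) be Bernoulli variables that are
independent given \(x\), with means
\[
 p_c(x)\triangleq s\one_{B_c}(x)+(1-s)\epsilon\one_{B'_c}(x).
\]
Put \(F(s)\triangleq\E f_k(\sum_cX_c)\). Then \(F(1)=\E f_k(Z)\), while
\eqref{eq:lecam} gives
\begin{equation}\label{eq:start}
 \liminf_nF(0)\geq\E f_k(Y_\mu)-k\mu e^{-j}.
\end{equation}
Define
\[
 \Phi_c(x)\triangleq\Pr\Bigl(\sum_{a\neq c}X_a\leq k-1\Bigm|x\Bigr).
\]
This is a nonincreasing function of each \(p_a(x)\). Given \(x\), the mean of
\(f_k(\sum_cX_c)\) is affine in each \(p_c(x)\), with slope \(-\Phi_c(x)\).
Therefore
\[
 F'(s)=\sum_c\E\bigl[(\epsilon\one_{B'_c}-\one_{B_c})\Phi_c\bigr].
\]
Let \(T_c:B_c\to B'_c\) move each point directly away from \(c\), so that the
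volume of the ball about \(c\) through the point is multiplied by
\(1/\epsilon\). This map carries the uniform law on \(B_c\) to the uniform law
on \(B'_c\). Hence
\begin{equation}\label{eq:derivative}
 F'(s)=\E\sum_{c:\,x\in B_c}\bigl(\Phi_c(T_cx)-\Phi_c(x)\bigr).
\end{equation}

\paperparagraph{Good points}
Fix \(D\geq2j+1\) and \(0<\eta<1\). Call \(x\) \emph{good} if
\begin{enumerate}
\item no codeword has depth below \(-D\);
\item no two codewords with depths in \([-D,D]\) have overlap at most
\(-\eta\);
\item no codeword has depth in \((0,2j\eta]\cup(j,j+2j\eta]\).
\end{enumerate}
Lemmas~\ref{lem:geometry}(i) and \ref{lem:obtuse} give
\begin{equation}\label{eq:bad}
 \limsup_n\Pr(x\text{ is not good})
 \leq\mu e^{-D}+\mu(1+e^j)(e^{2j\eta}-1).
\end{equation}

Let \(x\in B_c\) be good. By Lemma~\ref{lem:geometry}(i), \(T_c\) increases the
depth of \(c\) by \(j+o(1)\). By (iii), it is therefore a step of size
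\(j+o(1)\) in direction \(-u_c(x)\). For a codeword \(a\) with
\(|r_a(x)|\leq D\), parts (ii) and (iii) give, for large \(n\),
\[
 r_a(T_cx)-r_a(x)=jQ(a,c)+o(1)\geq-2j\eta .
\]
By the third condition, the step does not carry \(x\) from outside \(B_a\) or
\(B'_a\) into that ball. If instead \(r_a(x)>D\), then \(T_cx\notin B'_a\),
because a step of size \(j+o(1)\) from a point of \(B'_a\) ends in
\(\{r_a\leq2j+o(1)\}\).

Thus \(p_a(T_cx)\leq p_a(x)\) for all \(a\neq c\), and so
\(\Phi_c(T_cx)\geq\Phi_c(x)\). Good points make a nonnegative contribution to
\eqref{eq:derivative} for every \(s\).

\paperparagraph{The remaining points}
If \(x\in B_c\), then \(Z(x)-1\) of the other variables \(X_a\) have mean at
least \(s\). Consequently, whenever \(Z=Z(x)\geq1\),
\[
 \int_0^1\sum_{c:\,x\in B_c}\Phi_c(x)\,ds
 \leq Z\sum_{i<\min(k,Z)}\binom{Z-1}i\int_0^1s^i(1-s)^{Z-1-i}\,ds
 =\min(k,Z)\leq k .
\]
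Integrating \eqref{eq:derivative} yields
\[
 F(1)\geq F(0)-k\Pr(x\text{ is not good}).
\]
Insert \eqref{eq:start} and \eqref{eq:bad}, let \(\eta\to0\) and
\(D\to\infty\), and finally let \(j\to\infty\). This gives
\(\liminf\E f_k(Z)\geq\E f_k(Y_\mu)\).
\end{proof}

\section{Hamming spaces}\label{sec:hamming}

In Hamming space a single step already changes the distances to nearby
codewords by amounts of order one, so the monotonicity used above is not
available. We study the joint law of these changes instead. The hypotheses of
Theorem~\ref{thm:hamming} are in force throughout this section.

\subsection{Step laws}

Put \(r_c(x)\triangleq d(x,c)-t\), and let \(Z_j(x)\) count the codewords of
depth at most \(j\). The ratio of consecutive sphere sizes gives, for each
fixed integer \(j\),
\begin{equation}\label{eq:theta}
 \E Z_j\to\mu\theta^j,\qquad\theta\triangleq\frac{(q-1)(1-\delta)}\delta>1 .
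\end{equation}

For a tuple \(\bc\) of \(k\) distinct codewords, let
\(r_\bc(x)\in\mathbb Z^k\) be its vector of depths. Its \emph{step law}
\(P_{\bc,x}\) is the distribution of
\(\omega=r_\bc(y)-r_\bc(x)\in\{-1,0,1\}^k\) for a uniform neighbor \(y\) of
\(x\). Changing one coordinate of \(x\) changes this law by at most \(1/n\) in
total variation. Hence the increments of \(r_\bc\) during a fixed number of
steps of simple random walk from \(x\) are, up to total variation \(o(1)\),
independent with law \(P_{\bc,x}\).

At bounded depth, each one-dimensional marginal of the step law converges to
the law \(p\) given by
\[
 p(1)=1-\delta,\qquad p(0)=\frac{(q-2)\delta}{q-1},\qquad
 p(-1)=\frac\delta{q-1}.
\]
Its mean \(v\) is positive. For a law \(P\) on \(\{-1,0,1\}^k\), define
\[
 J(P)\triangleq\sum_\omega P(\omega)\log\frac{P(\omega)}{P(-\omega)}
 \in[0,\infty].
\]
This is the relative entropy of \(P\) with respect to its reflection. It is
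lower semicontinuous, and \(J(p)=v\log\theta\).

We say that \(P\) \emph{occurs} if there is a \(D\) with the following
property: for every neighborhood \(U\) of \(P\), the probability that some
tuple has depths in \([-D,D]\) and step law in \(U\) does not tend to zero.
Marginals of an occurring law occur. By compactness, if an open set contains
all occurring laws on \(\{-1,0,1\}^k\), then for every fixed \(D\), with high
probability, it contains the step laws of all \(k\)-tuples with depths in
\([-D,D]\).

The next lemma takes the place of Lemma~\ref{lem:obtuse}.

\begin{lemma}\label{lem:return}
Let \(P\) be an occurring law on \(\{-1,0,1\}^k\). Suppose that there are a
neighborhood \(U_0\) of \(P\) and constants \(K,\ell\geq1\) such that, for
every fixed \(j\), with high probability at most \(KZ_j^\ell\) tuples have
depths in \([0,j]\) and step law in \(U_0\). Then \(J(P)\leq\ell J(p)\). In
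particular, every occurring law satisfies \(J(P)\leq kJ(p)\).
\end{lemma}

\begin{proof}
Suppose that \(J(P)>\ell v\log\theta\). Choose \(\kappa\) and \(\eta>0\) with
\[
 \ell(v+2\eta)\log\theta<\kappa<\kappa+\eta<J(P).
\]
The variational formula for relative entropy reads
\[
 J(P)=\sup_g\bigl(\E_Pg(\omega)-\log\E_Pe^{g(-\omega)}\bigr).
\]
It provides a real function \(g\) such that
\[
 \E_{P'}\,g(\omega)>\kappa+\eta\qquad\text{and}\qquad
 \E_{P'}\,e^{g(-\omega)}<1
\]
for \(P'=P\), and hence for all \(P'\) in an open neighborhood
\(U'\subseteq U_0\) of \(P\). Let \(U\) be a neighborhood of \(P\) whose closure
lies in \(U'\). Fix \(D\), let \(\mathcal E\) be the event that some tuple has
depths in \([-D,D]\) and step law in \(U\) at \(x\), and let \(\bc\) be the
first such tuple.

Fix a large \(m\), run simple random walk \(x=x_0,\ldots,x_m\), and let
\(\omega^1,\ldots,\omega^m\) be the increments of \(r_\bc\). Put
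\(j=\lfloor(v+\eta)m\rfloor\). Let \(\mathcal E'\subseteq\mathcal E\) be the
event that
\begin{itemize}
\item \(\sum_ig(\omega^i)\geq\kappa m\);
\item at \(x_m\), the tuple \(\bc\) has depths in \([0,j]\) and step law in
\(U'\);
\item at most \(K\theta^{\ell(v+2\eta)m}\) tuples have the preceding property.
\end{itemize}
Chebyshev's inequality controls the first two conditions. The hypothesis,
\eqref{eq:theta}, and Markov's inequality control the third. Thus
\(\limsup_n\Pr(\mathcal E\setminus\mathcal E')\to0\) as \(m\to\infty\).

Given \(x_m\), the reversed path is a simple random walk, and its increments
are the negatives of the original ones. For any fixed tuple with step law in
\(U'\) at \(x_m\), the exponential Markov inequality bounds the probability of
the first condition by \(e^{-\kappa m}+o(1)\). Therefore
\[
 \limsup_n\Pr(\mathcal E')\leq K\theta^{\ell(v+2\eta)m}e^{-\kappa m},
\]
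which tends to zero as \(m\to\infty\). So \(\Pr(\mathcal E)\to0\) for every
\(D\), contradicting the assumption that \(P\) occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}(a)]
Suppose that \(\Pr(Z=1)\to1\) along a subsequence. By \eqref{eq:theta}, for
some \(D\) the covering codeword has depth at least \(-D\) with probability at
least \(1/2\). At most \(D\) random steps then bring it to depth zero with
probability bounded below. Since the walk is stationary, a fraction of the
points \(x\) that is bounded below have a codeword \(a\) of depth zero.

For all but \(o(1)\) of these points, a fraction \(1-o(1)\) of the neighbors
are covered exactly once. A fraction \(1-\delta+o(1)\) of the neighbors lie
outside the ball around \(a\), so some codeword \(b\) has depth one. The
increments \((-1,-1)\) and \((0,-1)\) of the pair \((a,b)\) lead to doubly
covered neighbors, so they have probability \(o(1)\).

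By compactness and Lemma~\ref{lem:return}, there is a law \(P\) with marginals
\(p\), with \(J(P)<\infty\), and with \(P(-1,-1)=P(0,-1)=0\). Finiteness of
\(J\) forces \(P(1,1)=P(0,1)=0\). Then \(p(1)=P(-1,1)\leq p(-1)\), a
contradiction.
\end{proof}

\subsection{The moment bound}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}(b)]
Pass to a subsequence along which the \(k\)th factorial moment of \(Z\) has a
finite limit \(M\). We must show that \(M\geq\mu^k\).

A codeword of depth at most \(j\) has depth at most zero after \(j\) random
steps with probability bounded below. Hence
\(Z_j(x)\leq C_j\E[Z(x_j)\mid x]\) for a constant \(C_j\), and \(\E Z_j^k\) is
bounded for each fixed \(j\). For \(r\in\mathbb Z^k\), consider the measure
\[
 A\longmapsto\E\bigl|\{\bc:r_\bc(x)=r,\ P_{\bc,x}\in A\}\bigr|
\]
on the compact space of laws. Along a further subsequence, these measures
converge weakly to finite measures \(\nu_r\), carried by laws with marginals
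\(p\). The measure \(\bar\nu\triangleq\sum_{r\leq0}\nu_r\), where the
inequality is coordinatewise, has mass at most \(M\).

Count from each end the edges of the Hamming graph along which \(r_\bc\)
changes from \(r\) to \(r+\omega\). In the limit this gives
\begin{equation}\label{eq:balance}
 P(\omega)\,\nu_r(dP)=P(-\omega)\,\nu_{r+\omega}(dP).
\end{equation}
Take densities of all the \(\nu_r\) with respect to a common measure. For
almost every \(P\) at which some density is positive, \eqref{eq:balance} shows
that the support of \(P\) is symmetric under \(\omega\mapsto-\omega\). It also
shows that the ratios \(P(\omega)/P(-\omega)\) have product one along any
sequence of support vectors with sum zero. Thus
\begin{equation}\label{eq:linear}
 P(\omega)=e^{L_P(\omega)}P(-\omega)\qquad\text{on the support of }P,
\end{equation}
for a linear form \(L_P\) on the span of the support. This span contains the
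mean vector \(v\one\), where \(\one=(1,\ldots,1)\), and
\(J(P)=vL_P(\one)\).

There are finitely many possible supports. Hence there is an integer
\(j_0\geq1\) such that \(j_0\one\) always lies in the lattice generated by the
support. Iterating \eqref{eq:balance}, we obtain
\begin{equation}\label{eq:shift}
 \nu_{r+j\one}(dP)=e^{jJ(P)/v}\,\nu_r(dP)\qquad\text{whenever }j_0\mid j.
\end{equation}

Let \(A\) be the closed set \(\{J\leq kJ(p)\}\), and let \(A'\) be a closed
neighborhood of it. By Lemma~\ref{lem:return}, with high probability all tuples
with depths in \([-D,j]\) have step law in \(A'\). Let \(W\) be the number of
codewords with depths in \([-D,j]\) on this event, and zero otherwise. Since
\(\E Z_j^2\) is bounded, \(\E W\to\mu\theta^j-\mu\theta^{-D-1}\). These
codewords form at least \((W-k)_+^k\) tuples. Apply Jensen's inequality, let
\(n\to\infty\), shrink \(A'\) to \(A\), and let \(D\to\infty\). The result is
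\[
 \sum_{r\leq j\one}\nu_r(A)\geq(\mu\theta^j-k)_+^k .
\]
By \eqref{eq:shift}, for \(j_0\mid j\) this says
\[
 \int_Ae^{j(J(P)-kJ(p))/v}\,\bar\nu(dP)\geq(\mu-k\theta^{-j})_+^k .
\]
Letting \(j\to\infty\) and using dominated convergence gives
\begin{equation}\label{eq:mass}
 M\geq\bar\nu\{P:J(P)=kJ(p)\}\geq\mu^k .
\end{equation}

For \(k=2\) we conclude that \(\Var Z\geq\mu-o(1)\), that is,
\(D_t(\C)\geq(1-o(1))V_t/N\). For a uniformly random \(N\)-subset, \(Z(x)\) is
hypergeometric, with variance at most its mean. So some code has
\(D_t(\C)\leq V_t/N\).
\end{proof}

\subsection{Independence and the Poisson law}

\begin{lemma}\label{lem:pairs}
If \(\Var Z\to\mu\), or if \eqref{eq:binomial} holds, then no law on
\(\{-1,0,1\}^2\) other than \(p\otimes p\) occurs.
\end{lemma}

\begin{proof}
Assume \eqref{eq:binomial}. Fix \(D\) and a neighborhood \(U\) of
\(p\otimes p\). The probability that a given pair has depths in \([-D,D]\) and
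step law outside \(U\) depends only on the distance between its two words. The
expected number of such pairs is therefore at most \(e^{o(n)}N^2\) times the
same probability for two independent uniform words. These words both have
depths in \([-D,D]\) with probability \(O(N^{-2})\). Given their depths, they
are independent and uniform on spheres about \(x\), so by Hoeffding's
inequality their step law lies outside \(U\) with exponentially small
probability. The expected number of such pairs tends to zero.

Now assume \(\Var Z\to\mu\), and apply the preceding proof with \(k=2\) to an
arbitrary subsequence. Equality holds in \eqref{eq:mass}, so \(\bar\nu\) is
carried by \(\{J=2J(p)\}\). By \eqref{eq:shift}, so is every \(\nu_r\). It
suffices to show that a limit \(P\) of step laws that has marginals \(p\),
satisfies \eqref{eq:linear}, and has \(J(P)=2J(p)\) must be \(p\otimes p\).

For a pair \((a,b)\), let \(\alpha\) be the limiting fraction of coordinates
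with \(a_i=x_i\neq b_i\). Since the marginals agree, this is also the fraction
with \(b_i=x_i\neq a_i\). Let \(\beta\) be the fraction with
\(a_i=b_i\neq x_i\), and let \(\beta'\) be the fraction with three distinct
symbols. Then \(\alpha+\beta+\beta'=\delta\). These numbers determine \(P\),
which is symmetric in its two arguments, and
\[
 P(1,1)=1-\delta-\alpha,\quad P(-1,-1)=\frac\beta{q-1},\quad
 P(1,0)=\frac{(q-2)\alpha}{q-1},\quad P(-1,0)=\frac{\beta'}{q-1}.
\]
Symmetry and \(L_P(\one)=2\log\theta\) give
\(L_P(\omega)=(\omega_1+\omega_2)\log\theta\). So \eqref{eq:linear} expresses
\(\beta\) and \(\beta'\) in terms of \(\alpha\), and
\[
 \alpha+\frac{(q-1)(1-\delta-\alpha)}{\theta^2}+\frac{(q-2)\alpha}\theta
 =\delta .
\]
The coefficient of \(\alpha\) is \((1-1/\theta)(1+(q-1)/\theta)>0\). The unique
solution is \(\alpha=\delta(1-\delta)\), with \(\beta=\delta^2/(q-1)\) and
\(\beta'=(q-2)\delta^2/(q-1)\). These values give \(P=p\otimes p\).
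\end{proof}

\begin{lemma}[Pairwise independence implies independence]\label{lem:tuples}
If no law on \(\{-1,0,1\}^2\) other than \(p\otimes p\) occurs, then for every
\(k\) no law on \(\{-1,0,1\}^k\) other than \(p^{\otimes k}\) occurs.
\end{lemma}

\begin{proof}
Let \(P\neq p^{\otimes k}\) occur, with \(k\geq3\) minimal. All its proper
marginals are products, and \(\omega_k\) is not independent of the other
coordinates. Hence there are functions \(F,H\), bounded by one in absolute
value, and a number \(\tau>0\) such that \(\E_pH=0\) and
\[
 \E_P\bigl[F(\omega_1,\ldots,\omega_{k-1})H(\omega_k)\bigr]>\tau .
\]
Let \(U_0\) be the open set of laws satisfying this inequality.

Fix \(j\), and write \(\omega_c\) for the increment of \(r_c\) at a uniform
neighbor of \(x\). With high probability, any two distinct codewords \(c,c'\)
with depths in \([0,j]\) satisfy
\(\E[H(\omega_c)H(\omega_{c'})\mid x]\leq\tau^2/2\). Suppose that \(K\) such
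codewords each extend the same \((k-1)\)-tuple to a tuple with step law in
\(U_0\). Summing over these codewords and applying the Cauchy--Schwarz
inequality gives
\[
 K^2\tau^2\leq\E\Bigl[\Bigl(\sum_cH(\omega_c)\Bigr)^2\Bigm|x\Bigr]
 \leq K+\frac{K^2\tau^2}2 .
\]
Thus \(K\leq2/\tau^2\). Lemma~\ref{lem:return} applies with \(\ell=k-1\) and
gives \(J(P)\leq(k-1)J(p)\).

The marginal obtained by deleting any coordinate \(l\) already has
\(J=(k-1)J(p)\). By the chain rule for relative entropy, the conditional laws
of \(\omega_l\) under \(P\) and under its reflection must agree. Hence, on the
support of \(P\),
\[
 \frac{P(\omega)}{P(-\omega)}=\theta^{\sum_{i\neq l}\omega_i}
 \qquad\text{for every }l .
\]
Comparing \(l=1\) with \(l=2\) shows that \(\omega_1=\omega_2\) almost surely.
This contradicts their independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}(c) and (d)]
The hypothesis of (c) says that \(\Var Z\to\mu\). So Lemmas~\ref{lem:pairs} and
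\ref{lem:tuples} apply in both cases, and by Lemma~\ref{lem:test} it suffices
to prove \eqref{eq:poisson} for \(f_k\).

Fix \(D\) and \(m\), and run simple random walk \(x=x_0,\ldots,x_m\). Outside an
event of probability at most \(\mu\theta^{-D}+o(1)\), only codewords with
depths in \([-D,m]\) at \(x\) can contribute to \(Z(x_m)\). Their number is
tight. By Lemma~\ref{lem:tuples}, with high probability their depths perform
independent random walks with step law \(p\), up to total variation \(o(1)\).

Let \(\Sigma_m\) be a sum of \(m\) independent variables with law \(p\). Up to
the errors just described, \(Z(x_m)\) is, given \(x\), a sum of independent
Bernoulli variables with means at most
\(\epsilon_m\triangleq\Pr(\Sigma_m\leq D)\). The expected sum of these means is
at most \(\E Z(x_m)+o(1)=\mu+o(1)\). Since \(x_m\) is uniform,
\eqref{eq:lecam} gives
\[
 \liminf_n\E f_k(Z)\geq\E f_k(Y_\mu)-k\mu\epsilon_m-k\mu\theta^{-D}.
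\]
Because \(v>0\), we have \(\epsilon_m\to0\) as \(m\to\infty\). Letting
\(m\to\infty\) and then \(D\to\infty\) completes the proof.
\end{proof}

\section{Consequences for channel coding and quantization}
\label{sec:applications}

Both corollaries follow by integrating the covering bound of
Theorem~\ref{thm:main} over the radius.

\begin{proof}[Proof of Corollary~\ref{cor:quantizer}]
The upper bound is \eqref{eq:zador}. For the lower bound, take any sequence of
periodic sets with one point per unit volume, and put
\(U\triangleq v_n\,d(x,\C)^n\). Then \(\Pr(U>\mu)\) is the fraction left
uncovered at density \(\mu\), and
\[
 \E\log U=\int_0^\infty\bigl(\Pr(U>\mu)-\one_{\{\mu<1\}}\bigr)\frac{d\mu}\mu .
\]
Since \(\Pr(U>\mu)\geq1-\mu\), the integrand is at least
\(-\one_{\{\mu<1\}}\). Fatou's lemma and Theorem~\ref{thm:main} give
\[
 \liminf\E\log U\geq
 \int_0^\infty\bigl(e^{-\mu}-\one_{\{\mu<1\}}\bigr)\frac{d\mu}\mu=-\gamma .
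\]
Finally, \(v_n^{2/n}\,\E\,d(x,\C)^2=\E U^{2/n}\geq1+\frac2n\E\log U\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:channel}]
Normalize the codewords to unit length. An optimal decoder chooses the codeword
nearest to the direction of the received vector. The density of this direction
decreases with its angle from the sent codeword. Its law is therefore a mixture
of uniform laws on caps about that codeword; let \(\varphi\) be the random
radius of the cap. If \(\operatorname{cov}(\varphi)\) is the measure covered by
the caps of radius \(\varphi\) around \(\C\), then the probability of correct
decoding is
\begin{equation}\label{eq:success}
 \E\,\frac{\operatorname{cov}(\varphi)}{N\Omega(\varphi)} .
\end{equation}

\paperparagraph{The law of the radius}
Put \(L\triangleq\log\Omega(\Theta)\) and
\(L^*\triangleq\log\Omega(\varphi)\). Given \(\varphi\), the variable
\(L^*-L\) is standard exponential. Hence the density of \(L\) is
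\(g(\ell)=\E[e^{\ell-L^*}\one_{\{L^*>\ell\}}]\), and
\begin{equation}\label{eq:mixing}
 \Pr(L^*\leq\ell)=\Pr(L\leq\ell)-g(\ell).
\end{equation}
We have \(\cot\Theta=(\sqrt{nS}+\xi)/\chi\), where \(\xi\) is standard normal
and \(\chi^2\) is an independent chi-squared variable with \(n-1\) degrees of
freedom. With \(\phi\) denoting the standard normal density, the variable
\(T\triangleq\sqrt n(\cot\Theta-\sqrt S)\) has density
\[
 z\longmapsto\E\Bigl[\frac\chi{\sqrt n}\,
 \phi\Bigl(\sqrt S(\chi-\sqrt n)+\frac{z\chi}{\sqrt n}\Bigr)\Bigr].
\]
This converges locally uniformly to a centered normal density. Since
\(\Omega'(\vartheta)/\Omega(\vartheta)\sim n\cot\vartheta\) on compact subsets
of \((0,\pi/2)\), we have \(dL/dT\sim-\sqrt{nS}/(1+S)\) for bounded \(T\).

Put \(\ell_n\triangleq-\log M_{\rm sp}\), so that
\(\Pr(L\leq\ell_n)=1-\varepsilon\). The preceding estimates give a constant
\(b>0\) such that
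\begin{equation}\label{eq:local}
 \sqrt n\,g(\ell_n+u)\to b\qquad\text{uniformly for }|u|\leq2\log n .
\end{equation}
Fix \(a\in\mathbb R\), let \(N=\lfloor e^aM_{\rm sp}\rfloor\), and put
\(U\triangleq L^*+\log N\). By \eqref{eq:mixing} and \eqref{eq:local},
\[
 \Pr(U\leq0)=1-\varepsilon-\frac{b(a+1)+o(1)}{\sqrt n},\qquad
 \sqrt n\Pr(u_1<U\leq u_2)\to b(u_2-u_1).
\]
Moreover, each unit interval in \([-\log n,\log n]\) contains \(U\) with
probability \(O(n^{-1/2})\).

\paperparagraph{Comparison with a random code}
Put \(\psi(u)\triangleq e^{-u}(1-\exp(-e^u))\). For any code, the ratio in
\eqref{eq:success} is at most \(\min(1,e^{-U})\). By Theorem~\ref{thm:main},
applied along subsequences, it is at most \(\psi(U)+o(1)\) uniformly for
bounded \(U\). For independent uniform codewords, its mean is at least
\(\psi(U)\).

We have \(|\psi(u)-\one_{\{u\leq0\}}|\leq e^{-|u|}\). The identity
\(\int e^{su}\psi(u)\,du=\Gamma(s)/(1-s)\), valid for \(0<s<1\), gives as
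\(s\downarrow0\)
\[
 \int_{-\infty}^\infty\bigl(\psi(u)-\one_{\{u\leq0\}}\bigr)\,du=1-\gamma .
\]
The upper and lower bounds therefore agree to within \(o(n^{-1/2})\), and the
optimal probability of correct decoding with \(N\) codewords is
\[
 \Pr(U\leq0)+\frac{b(1-\gamma)+o(1)}{\sqrt n}
 =1-\varepsilon-\frac{b(a+\gamma)+o(1)}{\sqrt n}.
\]
For large \(n\), this exceeds \(1-\varepsilon\) if \(a<-\gamma\) and is smaller
than \(1-\varepsilon\) if \(a>-\gamma\). The optimal probability is
nonincreasing in \(N\), since one can delete a codeword with the largest error
probability. This proves the corollary.
\end{proof}

\section{Conclusions and open problems}

On high-dimensional spheres and in Euclidean space, no choice of centers brings
equal balls asymptotically closer to a tiling than a random choice does, under
any convex measure of the covering number. In the two classical problems
treated here, the gap between the sphere bound and the random coding bound thus
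closes on the side of random coding. In Hamming space, the minimizers of total
quadratic discrepancy are perfect codes whenever these exist \cite{Zab}. At a
single linear radius and fixed density, the minimizers instead have the
statistics of a random code. Three questions remain.

\begin{enumerate}
\item \emph{Does every code in Hamming space obey the Poisson bound at a linear
radius?} By the last proof in Section~\ref{sec:hamming}, a counterexample would
have to place two codewords with dependent increments near a positive fraction
of all points. A positive answer would give the analogue of
Corollary~\ref{cor:channel} for the binary symmetric channel.

\item \emph{At what radius do approximate tilings disappear?} They exist at
radius one over prime-power alphabets \cite{KP}, and
Theorem~\ref{thm:hamming}(a) excludes them at linear radius. Our argument does
not locate the transition.

\item \emph{How large is the error term in Theorem~\ref{thm:main}?} The proof is
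qualitative. A sharp rate would measure how much a structured code can gain
over a random one in a given dimension.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AA} L.-P. Arguin and M. Aizenman, ``On the structure of
quasi-stationary competing particle systems,'' \emph{Ann. Probab.}, vol.~37,
2009.

\bibitem{BHJ} A. D. Barbour, L. Holst, and S. Janson, \emph{Poisson
Approximation}. Oxford University Press, 1992.

\bibitem{Barg} A. Barg, ``Stolarsky's invariance principle for finite metric
spaces,'' \emph{Mathematika}, vol.~67, 2021.

\bibitem{Bennett} M. A. Bennett, ``Perfect 2-codes over arbitrary alphabets,''
arXiv:2607.27555, 2026.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices
and Groups}, 3rd ed. Springer, 1999.

\bibitem{EFR} P. Erd\H{o}s, L. Few, and C. A. Rogers, ``The amount of
overlapping in partial coverings of space by equal spheres,''
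\emph{Mathematika}, vol.~11, 1964.

\bibitem{GZ} V. Grishin and A. L. Zabokritskiy (Yohananov), ``Quantitative
tiling stability from quadratic discrepancy in Hamming spaces,''
arXiv:2608.25716, 2026.

\bibitem{HK} S. Hoehner and G. Kur, ``On the optimality of random partial
sphere coverings in high dimensions,'' arXiv preprint, 2025.

\bibitem{KP} G. A. Kabatianskii and V. I. Panchenko, ``Packings and coverings
of the Hamming space by unit balls,'' \emph{Probl. Inf. Transm.}, vol.~24,
1988.

\bibitem{LeCam} L. Le Cam, ``An approximation theorem for the Poisson binomial
distribution,'' \emph{Pacific J. Math.}, vol.~10, 1960.

\bibitem{Liggett} T. M. Liggett, ``Random invariant measures for Markov chains,
and independent particle systems,'' \emph{Z. Wahrsch. Verw. Gebiete}, vol.~45,
1978.

\bibitem{Moulin} P. Moulin, ``The log-volume of optimal codes for memoryless
channels, asymptotically within a few nats,'' \emph{IEEE Trans. Inf. Theory},
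vol.~63, 2017.

\bibitem{PB} M. Pathegama and A. Barg, ``Smoothing of binary codes, uniform
distributions, and applications,'' \emph{Entropy}, vol.~25, 2023.

\bibitem{PPV} Y. Polyanskiy, H. V. Poor, and S. Verd\'u, ``Channel coding rate
in the finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~56,
2010.

\bibitem{RA} A. Ruzmaikina and M. Aizenman, ``Characterization of invariant
measures at the leading edge for competing particle systems,''
\emph{Ann. Probab.}, vol.~33, 2005.

\bibitem{Shannon} C. E. Shannon, ``Probability of error for optimal codes in a
Gaussian channel,'' \emph{Bell Syst. Tech. J.}, vol.~38, 1959.

\bibitem{Slepian} D. Slepian, ``The one-sided barrier problem for Gaussian
noise,'' \emph{Bell Syst. Tech. J.}, vol.~41, 1962.

\bibitem{Stolarsky} K. B. Stolarsky, ``Sums of distances between points on a
sphere. II,'' \emph{Proc. Amer. Math. Soc.}, vol.~41, 1973.

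\bibitem{Talagrand} M. Talagrand, \emph{Mean Field Models for Spin Glasses},
vol.~II. Springer, 2011.

\bibitem{TT} V. Y. F. Tan and M. Tomamichel, ``The third-order term in the
normal approximation for the AWGN channel,'' \emph{IEEE Trans. Inf. Theory},
vol.~61, 2015.

\bibitem{Zab} A. L. Zabokritskiy (Yohananov), ``Perfect codes as exact
minimizers of quadratic discrepancy in \(q\)-ary Hamming spaces,''
arXiv:2608.01134, 2026.

\bibitem{Zador} P. L. Zador, ``Asymptotic quantization error of continuous
signals and the quantization dimension,'' \emph{IEEE Trans. Inf. Theory},
vol.~28, 1982.

\end{thebibliography}
\end{document}
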